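\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\def\H{H^\infty}
\def\T{\mathbb T}
\def\D{\mathbb D}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\e{\varepsilon}
\def\ov{\overline}
\def\dd{\partial\bar\partial}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[The Best Constant in the Corona Theorem]{The Best Constant in the Corona Theorem for $\H$, $\H+C$ and the Douglas Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

We compute the best constant in the Corona Theorem exactly. Its value is the same for $\H$, for the Sarason algebra $\H+C$, and for every other Douglas algebra except $L^\infty$. The method also completes the solution of the problem of ideals in $\H$.

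Let $A$ be a uniform algebra with maximal ideal space $M(A)$. For $w,\xi\in\C^n$ write $w\cdot\xi=\sum_j w_j\xi_j$, and let $|w|$ be the Euclidean norm. For $f\in A^n$ put $\|f\|=\max_{M(A)}|f|$. The quantities to be found are
$$
C_n(\delta,A)=\sup\Bigl\{\inf\{\|g\|: g\in A^n,\ f\cdot g=1\}:\ f\in A^n,\ \delta\le|f|\le1\text{ on }M(A)\Bigr\},
$$
for $0<\delta\le1$. They are the spectral characteristics of Nikolski \cite{ni}, in the normalization that is customary for the Corona Theorem. Clearly $C_1(\delta,A)=1/\delta$ and $C_n(\delta,L^\infty)=1/\delta$.

Carleson \cite{c} proved that $C_n(\delta,\H)$ is finite. Bounds independent of $n$ are due to Rosenblum \cite{ro}, Tolokonnikov \cite{to} and Uchiyama, whose bound has order $\delta^{-2}\log(1/\delta)$; see \cite[Appendix 3]{nik}. The constant was lowered by Trent \cite{trent} and by Treil and Wick \cite{tw}. From below, Tolokonnikov obtained the order $\delta^{-2}$, and Treil \cite{tr2} gained an iterated logarithm. To our knowledge the best estimates so far, for $n\ge2$ and small $\delta$, are
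$$
\frac{\kappa}{\delta^{2}}\log\log\frac1\delta\le C_n(\delta,\H)\le\frac1\delta+\frac{17}{\delta^2}\log\frac1\delta ,
$$
with $\kappa>0$ an absolute constant. Mortini and Wick \cite{mw} established the Corona Theorem with bounds for $\H+C$. For fixed $n$, their upper bound has order $\delta^{-4}\log(1/\delta)$, and their lower bound is that of Treil.

Given $0<\delta\le 1$, define $\tau\ge1$ and $K(\delta)$ by
\begin{equation}\label{K}
\cosh\tau+\frac{\sinh\tau}{\tau}=\frac{e}{\delta^2},\qquad
K(\delta)=\sqrt{\tau^2\cosh^2\tau-\sinh^2\tau}.
\end{equation}
The left side of the first equation increases from $e$ to $\infty$ on $[1,\infty)$. So $K$ is well defined, continuous and decreasing, and $K(1)=1$. Our main result, Theorem \ref{main}, states that
$$
C_n(\delta,A)=K(\delta)
$$
for all $n\ge2$, all $0<\delta\le1$ and all closed algebras $A$ with $\H\subseteq A\subsetneq L^\infty$. As $\delta\to0$,
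$$
K(\delta)=\frac{e}{\delta^2}\Bigl(\log\frac{2}{\delta^2}+o(1)\Bigr)\sim\frac{2e}{\delta^2}\log\frac1\delta .
$$
In particular, the logarithm in Uchiyama's estimate cannot be improved, even for two functions.

Both bounds come from one family of plurisubharmonic functions. They are the support functions of balls in the hyperplanes $\{g:w\cdot g=1\}$. The idea of solving the corona problem through such families of sets goes back to Berndtsson and Ransford \cite{br} and to S\l odkowski \cite{sl}. Our upper bound also uses duality, as in Wolff's proof \cite[Ch.~VIII]{ga}, and an exponential weight as in Uchiyama's lemma. For the lower bound we use Poletsky's theorem on analytic disks \cite{po} to show that \emph{every} valid corona estimate produces a member of the family. The problem then becomes an ordinary differential inequality, which can be solved explicitly. The constant $e$ in Uchiyama's lemma itself was recently shown to be sharp \cite{wx,uch}; we do not use this fact.

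The paper is organized as follows. In Section \ref{one} we study the family of plurisubharmonic functions and find its extremal member.

In Section \ref{two} we prove the main theorem. We deduce the exact order in $\delta$ of the spectral characteristics as they are normalized in \cite{mw}.

In Section \ref{three} we characterize the nondecreasing functions $\varphi$ for which $|h|\le\varphi(|f|)$ forces $h$ into the ideal generated by $f_1,\dots,f_n$. The sufficient condition of Treil \cite{tr3} turns out to be necessary.

\section{A Family of Plurisubharmonic Functions}\label{one}

Let $n\ge2$. We write $\langle\xi,w\rangle=\xi\cdot\ov w$ and $w\wedge\xi=(w_i\xi_j-w_j\xi_i)_{i<j}$. Lagrange's identity reads
\begin{equation}\label{lag}
\langle w\wedge\xi,w\wedge\zeta\rangle=|w|^2\langle\xi,\zeta\rangle-\langle\xi,w\rangle\langle w,\zeta\rangle .
\end{equation}
Let $R\ge0$ be a continuous function on an open interval $J$. For $w,\xi\in\C^n$ with $t=\log|w|^2\in J$, put
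$$
S_R(w,\xi)=\frac{\re\langle\xi,w\rangle+R(t)\,|w\wedge\xi|}{|w|^2}.
$$
This function is sublinear in $\xi$. By \eqref{lag} and the Cauchy--Schwarz inequality,
\begin{equation}\label{size}
S_R(w,\lambda w)=\re\lambda,\qquad |S_R(w,\xi)|^2\le e^{-t}\bigl(1+R(t)^2\bigr)|\xi|^2 .
\end{equation}
We call $R$ \emph{admissible} if $S_R$ is plurisubharmonic in $(w,\xi)$ when $n=2$. The first lemma shows that, for smooth positive $R$, the dimension plays no role.

\begin{lemma}\label{levi}
Let $R>0$ be smooth, let $p=R'/R$, and let $n\ge 2$. Then $S_R$ is plurisubharmonic if and only if
\begin{equation}\label{ode}
p'\ge0,\qquad p\ge1+R^{-2},\qquad p'\,(p-1-R^{-2})\ge p^2R^{-2}\qquad\text{on }J.
\end{equation}
\end{lemma}

\begin{proof}
Let $f(z)$ and $\xi(z)$ be holomorphic $\C^n$-valued germs with $t=\log|f|^2\in J$ and $H:=f\wedge\xi\ne0$. Put
$$
\alpha=\partial t,\qquad\omega=e^{-t}f\wedge f',\qquad E=\frac H{|H|},\qquad Y=\frac{H'+2(p-1)\alpha H}{|H|},
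$$
where $p$ is evaluated at $t$. Let $Y_\perp$ be the component of $Y$ orthogonal to $E$. We have $\dd t=|\omega|^2$, and $S_R(f,\xi)=\re c+N$ with
$$
c=e^{-t}\langle\xi,f\rangle,\qquad N=e^{-t}R(t)|H|.
$$
By \eqref{lag}, $\bar\partial c=e^{-2t}\langle H,f\wedge f'\rangle$. Therefore
$$
\dd c=e^{-t}\langle H'-2\alpha H,\omega\rangle=\frac NR\,\langle Y-2p\alpha E,\omega\rangle .
$$
Next,
$$
\partial\log N=\tfrac12\langle Y,E\rangle,\qquad
\dd\log N=p'|\alpha|^2+(p-1)|\omega|^2+\tfrac12|Y_\perp|^2 .
$$
We use $\dd N=N(\dd\log N+|\partial\log N|^2)$, add the two contributions, and complete the square. The result is
\begin{multline}\label{form}
\frac{\dd S_R(f,\xi)}{N}=\Bigl|\frac Y2+\frac\omega R\Bigr|^2+\frac{|Y_\perp|^2}4\\
+p'|\alpha|^2-\frac{2p}R\re\bigl(\alpha\langle E,\omega\rangle\bigr)+(p-1-R^{-2})|\omega|^2 .
\end{multline}

If \eqref{ode} holds, the second line is nonnegative. So $S_R$ is plurisubharmonic off the proper analytic subset $\{w\wedge\xi=0\}$. This set is removable, since $S_R$ is continuous.

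Conversely, suppose that $S_R$ is plurisubharmonic. We use germs with values in $\C^2$, so that $H$ is a scalar and $Y_\perp=0$. Let $\rho=e^{t/2}$ and $a,b\in\R$. Choose
$$
f(0)=(\rho,0),\qquad f'(0)=\rho(a,b),\qquad \xi(0)=(0,1).
$$
At the origin we have $\alpha=a$, $\omega=b$ and $E=1$. We can choose $\xi'(0)$ so that $Y=-2b/R$ there. Now \eqref{form} gives
$$
p'a^2-2pR^{-1}ab+(p-1-R^{-2})b^2\ge0\qquad(a,b\in\R),
$$
which is \eqref{ode}.
\end{proof}

The case of equality in the last part of \eqref{ode} can be integrated. For $0<\beta<1$ and $s\ge0$, let
\begin{equation}\label{T}
T(\beta,s)=\int_0^s\frac{(1-\beta^2)\tanh y}{1+\beta\tanh y}\,dy=\log(\cosh s+\beta\sinh s)-\beta s .
\end{equation}
For $0<\delta<1$ the definition \eqref{K} can be rewritten as
\begin{equation}\label{K2}
T(1/\tau,\tau)=\log\delta^{-2},\qquad K(\delta)^2=1+(\tau^2-1)\cosh^2\tau .
\end{equation}

\begin{lemma}\label{extremal}
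Let $0<\delta<1$. There is a smooth positive function $R$ on $(\log\delta^2,\infty)$ such that $S_R$ is plurisubharmonic for every $n\ge2$, and
$$
|S_R(w,\xi)|\le K(\delta)|\xi|\qquad\text{for }\delta<|w|\le1 .
$$
\end{lemma}

\begin{proof}
Put $\beta=1/\tau$, and define $R$ parametrically by
$$
t=\log\delta^2+T(\beta,s),\qquad R=\sqrt{\beta^{-2}-1}\,\cosh s\qquad(0<s<\infty).
$$
Differentiation gives
$$
p=\frac{1+\beta\tanh s}{1-\beta^2},\qquad p-1-R^{-2}=\beta p\tanh s,\qquad \frac{dp}{dt}=\frac{pR^{-2}}{\beta\tanh s}.
$$
Thus \eqref{ode} holds. Since $p\ge1+R^{-2}$, the function $e^{-t}(1+R^2)$ is increasing. By \eqref{K2}, the point $t=0$ corresponds to $s=\tau$, and the value there is $K(\delta)^2$. The estimate follows from \eqref{size}.
\end{proof}

Part (1) of the next lemma says that no admissible function does better. Part (2) is needed only in Section \ref{three}.

\begin{lemma}\label{length}
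Let $R$ be admissible on $J$, and let $a<b$ be points of $J$.
\begin{enumerate}
\item If $0<\delta<1$ and $1+R(b)^2<K(\delta)^2$, then $b-a\le\log\delta^{-2}$.
\item $e^{-b}R(b)-e^{-a}R(a)\ge\frac12e^{-a}(b-a-1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\sl Step 1: Smoothing.} For $y\in\R$ and $\e>0$ we have
$$
S_{R(\cdot+y)}(w,\xi)=S_R(e^{y/2}w,e^{y/2}\xi),\qquad S_{R+\e e^t}(w,\xi)=S_R(w,\xi)+\e|w\wedge\xi| .
$$
Hence admissibility is preserved, on a slightly smaller interval, if we convolve $R$ with a smooth probability density of small support and then add $\e e^t$. So $R$ is a uniform limit on $[a,b]$ of smooth positive admissible functions. It suffices to treat these, and by Lemma \ref{levi} we may assume \eqref{ode}.

\medskip
{\sl Step 2: Comparison with an exact solution.} Put $x=R^{-2}$ and
$$
k=\frac{2p-1-x}{p^2}=1-\frac{(p-1)^2+x}{p^2}.
$$
By \eqref{ode}, $0<k<1$ and $kp\ge1$. Since $x'=-2px$, we also get
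$$
k'=\frac{2}{p^3}\bigl(xp^2-p'(p-1-x)\bigr)\le0 .
$$
Write $k(a)=1-\beta^2$ with $0<\beta<1$. As $p$ is nondecreasing, $(1-\beta^2)p\ge1$ on $[a,b]$. The inequality $k\le 1-\beta^2$ is equivalent to
\begin{equation}\label{cmp}
\bigl((1-\beta^2)p-1\bigr)^2\ge\beta^2-(1-\beta^2)x ,
\end{equation}
and equality holds at $a$. In particular $R(a)^2\ge\beta^{-2}-1$. Since $R$ increases, we may write $R=\sqrt{\beta^{-2}-1}\,\cosh s$ on $[a,b]$, with $s=s(t)\ge0$ increasing. The right side of \eqref{cmp} is then $\beta^2\tanh^2s$, so
$$
(1-\beta^2)p\ge1+\beta\tanh s .
$$
Because $p\,dt=d\log R=\tanh s\,ds$, formula \eqref{T} yields
\begin{equation}\label{len}
b-a\le T\bigl(\beta,s(b)\bigr).
\end{equation}

\medskip
{\sl Step 3: Optimization.} Assume the hypothesis of (1), and let
$$
M=\sqrt{K(\delta)^2-1}=\sqrt{\tau^2-1}\,\cosh\tau .
$$
Then $R(b)<M$, and $T$ increases in its second variable. So the right side of \eqref{len} is at most the supremum of $T$ on the curve $\sqrt{\beta^{-2}-1}\,\cosh s=M$. This curve is the graph of
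$$
\beta(s)=\frac{\cosh s}{\sqrt{M^2+\cosh^2s}}\qquad(s\ge0).
$$
Along it, $\beta'=\beta(1-\beta^2)\tanh s\ge0$ and
$$
\frac{d}{ds}T(\beta(s),s)=\frac{(1-\beta^2)\sinh s+\beta'\sinh s}{\cosh s+\beta\sinh s}-\beta's=\beta'\Bigl(\frac1\beta-s\Bigr).
$$
The function $1/\beta(s)-s$ is decreasing and vanishes at $s=\tau$. Hence the supremum is $T(1/\tau,\tau)=\log\delta^{-2}$. This proves (1).

\medskip
{\sl Step 4: Proof of {\rm(2)}.} Let $q=e^{-t}R$. Then $q'=(p-1)q>0$ and $q''\ge p'q$. By \eqref{ode},
$$
q'q''\ge p'(p-1)q^2\ge q^2R^{-2}=e^{-2t}.
$$
Thus $q'(t)^2\ge e^{-2a}-e^{-2t}$ for $t\geq a$. So $q'(t)\ge\frac12e^{-a}$ for $t\ge a+1$, and (2) follows by integration.
\end{proof}

\section{Spectral Characteristics for Douglas Algebras}\label{two}

Let $\D$ be the unit disk, $\T$ the unit circle, and $\sigma$ normalized Lebesgue measure on $\T$. Let $A$ be a closed algebra with $\H\subseteq A\subseteq L^\infty(\T)$. For $f\in A^n$, the norm $\|f\|=\sup_{|\xi|=1}\|f\cdot\xi\|_\infty$ is the essential supremum of $|f|$ on $\T$. Denote by $\mathcal U_A$ the set of inner functions that are invertible in $A$.

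We recall three facts from \cite[Chs.~V and IX]{ga}. By the Chang--Marshall Theorem, the functions $\ov bf$ with $b\in\mathcal U_A$ and $f\in\H$ are dense in $A$. Consequently,
\begin{equation}\label{spec}
M(A)=\{m\in M(\H):|b(m)|=1\text{ for all }b\in\mathcal U_A\}.
\end{equation}
By the Douglas--Rudin Theorem, the inner functions and their conjugates generate $L^\infty$. So if $A\ne L^\infty$, some inner function is not invertible in $A$.

\subsection{The Upper Bound}

For a Douglas algebra, the corona condition gives information on only a part of the disk. The next proposition shows that this does not affect the constant.

\begin{proposition}\label{upper}
Let $0<\delta<\delta_1\le1$ and $0<\theta<1$. Let $f\in(\H)^n$ and $u\in\H$ have norm at most $1$, and suppose that
$$
|f(z)|\ge\delta_1\quad\text{at all points $z\in\D$ with }|u(z)|\ge\theta .
$$
Then for every $\e>0$ there are an integer $N\geq1$ and $g\in(\H)^n$ such that
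$$
\|g\|\le K(\delta)+9\e,\qquad\|f\cdot g-u^N\|\le9\e .
$$
\end{proposition}

\begin{proof}
The integer $N$ will depend only on $n,\delta,\delta_1,\theta$ and $\e$. By dilation and Montel's theorem, we may therefore assume that $f$ and $u$ are holomorphic near $\ov\D$ and that the hypotheses hold on $\ov\D$.

Let $S=S_R$ be as in Lemma \ref{extremal}. Choose a smooth $\chi:\C^n\to[0,1]$ that equals $0$ near $\{|w|\le\delta\}$ and equals $1$ near $\{|w|\ge\delta_1\}$. Put $v=|f|^2+|u|^2$, so that $0\le v\le2$. For $z\in\ov\D$ and $\xi\in\C^n$, define
$$
P_z(\xi)=\chi(f(z))\,S\bigl(f(z),u(z)^N\xi\bigr)+\e e^{v(z)}|\xi| ,
$$
the first term being $0$ if $|f(z)|\le\delta$.

\medskip
{\sl Step 1:} For large $N$, the function $V(z)=P_z(\xi(z))$ is subharmonic in $\D$ for every $\C^n$-valued polynomial $\xi$.

We may assume $\xi\not\equiv0$. The function $V$ is continuous, and it is smooth off a finite set. It suffices to show that $\dd V\ge0$ off that set.

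Put $\zeta=u^N\xi$ and $\gamma^2=|f'|^2+|u'|^2$. Below, $M_1,M_2,M_3$ denote constants depending only on $n$, $R$ and $\chi$. Where $f$ lies in the support of $\chi$, the function $S(f,\zeta)$ is subharmonic, and its definition gives
$$
|S(f,\zeta)|\le M_1|\zeta|,\qquad|\partial S(f,\zeta)|\le M_1\bigl(|\zeta||f'|+|\zeta'|\bigr).
$$
The derivatives of $\chi$ vanish at $f(z)$ unless $|f(z)|<\delta_1$, and in that case $|u(z)|<\theta$. So $\dd[\chi(f)S(f,\zeta)]\ge0$ at the points where $|u|\ge\theta$. At the other points,
$$
\dd\bigl[\chi(f)S(f,\zeta)\bigr]\ge-M_2\bigl(|\zeta||f'|^2+|\zeta'||f'|\bigr)
\ge-M_3N\theta^{N-1}\bigl(|\xi|\gamma^2+|\xi'|\gamma\bigr).
$$

For the second term of $V$, note that $\dd v=\gamma^2$ and $|\partial v|\le\sqrt2\,\gamma$. Put $Z=(\xi'+2\xi\,\partial v)/|\xi|$. Differentiating $\log(e^v|\xi|)$ as in the proof of Lemma \ref{levi}, we find
$$
\dd\bigl(e^v|\xi|\bigr)\ge|\xi|\bigl(\gamma^2+\tfrac14|Z|^2\bigr).
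$$
Since $|\xi'|\le|\xi|(|Z|+3\gamma)$, it follows that
$$
|\xi|\gamma^2+|\xi'|\gamma\le|\xi|\bigl(5\gamma^2+\tfrac14|Z|^2\bigr)\le5\,\dd\bigl(e^v|\xi|\bigr).
$$
Hence $\dd V\ge0$ as soon as $5M_3N\theta^{N-1}\le\e$. We fix such an $N$ for which also $\theta^N\le\e$.

\medskip
{\sl Step 2:} We construct $g$ by duality. On $L^1(\T,\C^n)$ consider the sublinear functional
$$
P(\xi)=\int_\T P_z(\xi(z))\,d\sigma(z).
$$
It satisfies $|P(\xi)|\le(K(\delta)+e^2\e)\|\xi\|_1$. By Step 1, $P(\xi)\ge0$ for all polynomials $\xi$ with $\xi(0)=0$. The Hahn--Banach Theorem provides a real-linear functional $\Lambda\le P$ that vanishes on these polynomials. Thus
$$
\Lambda(\xi)=\re\int_\T g\cdot\xi\,d\sigma,\qquad\text{with } g\in(\H)^n,\quad\|g\|\le K(\delta)+e^2\e .
$$
Now take $\xi=\lambda f$ with a scalar function $\lambda\in L^1$. By \eqref{size},
$$
\re\int_\T\lambda\,\bigl(f\cdot g-\chi(f)u^N\bigr)\,d\sigma\le e^2\e\|\lambda\|_1 .
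$$
So $|f\cdot g-\chi(f)u^N|\le e^2\e$ a.e.\ on $\T$. Finally, $|(1-\chi(f))u^N|\le\theta^N\le\e$, and $e^2+1<9$.
\end{proof}

\subsection{The Lower Bound}

A \emph{closed disk} in a domain $X\subseteq\C^d$ is a map that is holomorphic near $\ov\D$ and sends $\ov\D$ into $X$. We need the following theorem of Poletsky \cite{po}; see also \cite{bs,rosay}. It holds without any pseudoconvexity assumption on $X$.

\begin{theorem}[Poletsky]\label{pol}
Let $\Phi$ be upper semicontinuous on a domain $X\subseteq\C^d$. Then
$$
U(x)=\inf\Bigl\{\int_\T\Phi\circ\Gamma\,d\sigma:\ \Gamma\text{ a closed disk in }X,\ \Gamma(0)=x\Bigr\}
$$
is plurisubharmonic on $X$ or identically $-\infty$.
\end{theorem}

With Section \ref{three} in mind, we allow a general right-hand side in the Bezout equation. Let $\varphi:(0,1)\to[0,\infty)$ be nondecreasing, left continuous and not identically zero. Then
$$
D_\varphi=\{(w,\eta)\in\C^2\times\C:\ 0<|w|<1,\ |\eta|<\varphi(|w|)\}
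$$
is open and connected.

\begin{proposition}\label{envelope}
Let $C<\infty$. Suppose that for every closed disk $(f,h)$ in $D_\varphi$ there is $g\in(\H)^2$ with $f\cdot g=h$ and $\|g\|\le C$. Then there is a function $Q(t,\eta)\ge0$, defined for $t<0$ and $0\le\eta<\varphi(e^{t/2})$, such that:
\begin{enumerate}
\item $\eta^2+Q(t,\eta)^2\le C^2e^t$;
\item $Q$ is nondecreasing in $\eta$;
\item for $\eta>0$, the function $Q(\cdot,\eta)/\eta$ is admissible on the interval $\{t<0:\varphi(e^{t/2})>\eta\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Constant disks show that $|\eta|\le C|w|$ on $D_\varphi$. On $X=D_\varphi\times\C^2$ define the continuous function
\begin{align*}
\Phi(w,\eta,\xi)&=\max\{\re(a\cdot\xi):\ a\in\C^2,\ w\cdot a=\eta,\ |a|\le C\}\\
&=\frac{\re\bigl(\eta\langle\xi,w\rangle\bigr)+\sqrt{C^2|w|^2-|\eta|^2}\;|w\wedge\xi|}{|w|^2}.
\end{align*}
Let $U$ be as in Theorem \ref{pol}; clearly $U\le\Phi$. If $(f,h,\xi)$ is a closed disk in $X$ and $g$ is given by the hypothesis, then
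$$
\int_\T\Phi(f,h,\xi)\,d\sigma\ge\re\int_\T g\cdot\xi\,d\sigma=\re\bigl(g(0)\cdot\xi(0)\bigr)\ge-C|\xi(0)| .
$$
So $U$ is finite everywhere, and it is plurisubharmonic.

Let $V$ be a unitary matrix, $\omega\in\T$, $\lambda>0$ and $\mu\in\C$. We have
\begin{align*}
U(Vw,\omega\eta,\ov\omega\,V\xi)&=U(w,\eta,\xi),\\
U(w,\eta,\lambda\xi)&=\lambda U(w,\eta,\xi),\\
U(w,\eta,\xi+\mu w)&=U(w,\eta,\xi)+\re(\mu\eta).
\end{align*}
Indeed, $\Phi$ satisfies these identities, and the three substitutions are automorphisms of $X$. For the last identity we also use $\int h\,d\sigma=h(0)$. Put
$$
Q(t,\eta)=e^{t/2}\,U\bigl((e^{t/2},0),\eta,(0,1)\bigr).
$$
Given $(w,\eta,\xi)$, we can move $w$ to $(|w|,0)$ and $\eta$ to $|\eta|$, then remove the first coordinate of $\xi$, and then rotate and rescale the second one. The three identities thus give
$$
U(w,\eta,\xi)=\frac{\re\bigl(\eta\langle\xi,w\rangle\bigr)+Q(\log|w|^2,|\eta|)\,|w\wedge\xi|}{|w|^2}.
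$$

Now restrict $U$ to the points $((w_1,0),\eta,(0,\xi_2))$. There it equals
$$
\frac{|\xi_2|}{|w_1|}\,Q(\log|w_1|^2,|\eta|),
$$
which is finite, radial and subharmonic in each of the three variables. Subharmonicity in $\xi_2$ gives $Q\ge0$. Subharmonicity in $\eta$, on a disk centered at $0$, gives (2). Subharmonicity in $w_1$ shows that $e^{-t/2}Q$ is convex in $t$, hence continuous in $t$. For fixed $\eta>0$ we have $U/\eta=S_{Q(\cdot,\eta)/\eta}$, which gives (3). Finally, (1) follows from $U\le\Phi$.
\end{proof}

\begin{corollary}\label{lower}
Let $0<\delta<1$ and $0<C<K(\delta)$. There is a closed disk $f$ in $\{w\in\C^2:\delta<|w|<1\}$ such that every solution $g\in(\H)^2$ of $f\cdot g=1$ has $\|g\|>C$.
\end{corollary}

\begin{proof}
Suppose not. Then Proposition \ref{envelope} applies to the indicator function $\varphi$ of $(\delta,1)$, because a solution of $f\cdot g=1$ can be multiplied by $h$. Choose $\delta_1\in(\delta,1)$ and $\eta\in(0,1)$ with $C/\eta<K(\delta_1)$. The function $R=Q(\cdot,\eta)/\eta$ is admissible on $(\log\delta^2,0)$, and
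$$
1+R^2\le C^2/\eta^2<K(\delta_1)^2 .
$$
By Lemma \ref{length}(1), this interval has length at most $\log\delta_1^{-2}$. That contradicts $\delta_1>\delta$.
\end{proof}

\subsection{The Exact Constant}

\begin{theorem}\label{main}
Let $A$ be a closed algebra with $\H\subseteq A\subsetneq L^\infty(\T)$, for example $\H$ or $\H+C$. Let $n\ge2$ and $0<\delta\le1$. Then
$$
C_n(\delta,A)=K(\delta)=\sqrt{\tau^2\cosh^2\tau-\sinh^2\tau},
$$
where $\tau\ge1$ is the solution of $\cosh\tau+\tau^{-1}\sinh\tau=e/\delta^2$.
\end{theorem}

\begin{proof}
{\sl Step 1: $C_n(\delta,A)\le K(\delta)$.} Let $F\in A^n$ satisfy $\delta\le|F|\le1$ on $M(A)$. Fix $0<\delta_0<\delta_1<\delta$ and $0<\e<\delta-\delta_1$. By the Chang--Marshall Theorem there are $b\in\mathcal U_A$ and $f\in(\H)^n$ with $\|f\|\le1$ and $\|F-\ov bf\|<\e$. Then $|f|>\delta_1$ on $M(A)$, so the compact set
$$
Z=\{m\in M(\H):|f(m)|\le\delta_1\}
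$$
does not meet $M(A)$. By \eqref{spec}, at each point of $Z$ some member of $\mathcal U_A$ has modulus less than $1$. By compactness, a finite product $u\in\mathcal U_A$ of such functions satisfies $|u|<\theta$ on $Z$ for some $\theta\in(0,1)$. If $Z$ is empty, take $u=1$.

Proposition \ref{upper}, applied with $\delta_0$ in place of $\delta$, gives $N$ and $g$. Put $G=b\,\ov u^Ng\in A^n$. Then $\|G\|\le K(\delta_0)+9\e$, and
$$
F\cdot G-1=(F-\ov bf)\cdot G+\ov u^N(f\cdot g-u^N)
$$
has norm at most $\e(K(\delta_0)+9\e)+9\e$. For small $\e$, the function $F\cdot G$ is therefore invertible in $A$, and $G/(F\cdot G)$ solves the Bezout equation. Let $\e\to0$ and then $\delta_0\to\delta$.

\medskip
{\sl Step 2: $C_n(\delta,A)\ge K(\delta)$.} The case $\delta=1$ is trivial. We may take $n=2$, since zero components can be added. Let $0<C<K(\delta)$, and let $f$ be as in Corollary \ref{lower}. As in \cite{mw}, we compose $f$ with an inner function; we use an average in place of the Hoffman map used there.

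Choose an inner function $b$ that is not invertible in $A$, and a point $m\in M(A)$ with $b(m)=0$. Extend $m$ to a functional $\mu$ of norm one on $L^\infty$. Since $\mu(1)=1$, it is positive. The pair $F=f\circ b$ satisfies $\delta\le|F|\le1$ on $M(A)$, because its Gelfand transform is $f\circ\hat b$.

Let $G\in A^2$ solve $F\cdot G=1$. Define a holomorphic map $g:\D\to\C^2$ by
$$
g(z)=\mu\Bigl(\frac{G}{1-z\ov b}\Bigr).
$$
For $k\ge1$ we have $\mu(Gb^k)=0$ and $\mu(b^k)=\mu(\ov b^k)=0$. Hence
$$
g(z)=\mu\Bigl(G\,\frac{1-|z|^2}{|1-z\ov b|^2}\Bigr),\qquad\mu\Bigl(\frac{1-|z|^2}{|1-z\ov b|^2}\Bigr)=1,
$$
and so $\|g\|\le\|G\|$. Moreover,
$$
\frac{F-f(z)}{1-z\ov b}=b\,\frac{f\circ b-f(z)}{b-z}\in b\,(\H)^2 ,
$$
so $\mu$ annihilates the product of this vector with $G$. Consequently
$$
f(z)\cdot g(z)=\mu\Bigl(\frac{F\cdot G}{1-z\ov b}\Bigr)=\mu\Bigl(\frac1{1-z\ov b}\Bigr)=1 .
$$
Thus $\|G\|\ge\|g\|>C$. Let $C\to K(\delta)$.
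\end{proof}

To obtain the asymptotic formula of the Introduction, observe that \eqref{K} gives
$$
\delta^2K(\delta)=e\,\tau\sqrt{\frac{\tau-\tanh\tau}{\tau+\tanh\tau}}=e\bigl(\tau-1+O(1/\tau)\bigr),\qquad
\tau=1+\log\frac2{\delta^2}+O(1/\tau).
$$

The characteristic $c_n(\delta,A)$ of \cite{mw} is normalized differently. The data satisfy $\max_j\|f_j\|_\infty\le1$ and $\sum_j|f_j|\ge\delta$ on $M(A)$, and a solution is measured by $\max_j\|g_j\|_\infty$.

\begin{corollary}
Let $A$, $n$ and $\delta$ be as in Theorem \ref{main}, and let $\nu=\lfloor n/2\rfloor$. Then
$$
\frac{K(\delta/\nu)}{\sqrt2\,\nu}\le c_n(\delta,A)\le\frac{K(\delta/n)}{\sqrt n}.
$$
In particular, for each fixed $n\ge2$, the exact order of $c_n(\delta,\H+C)$ as $\delta\to0$ is $\delta^{-2}\log(1/\delta)$.
\end{corollary}

\begin{proof}
If $f$ is as in the definition of $c_n$, then $\delta/n\le|f|/\sqrt n\le1$. Theorem \ref{main}, applied to $f/\sqrt n$, gives the upper bound.

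For the lower bound, take a pair $F$ with $\delta/\nu\le|F|\le1$. Repeat each component $\nu$ times, and append a zero if $n$ is odd. The resulting $n$-tuple is allowed in the definition of $c_n$. From any solution $g$ for it we obtain, by adding components, a solution for $F$ of norm at most $\sqrt2\,\nu\max_j\|g_j\|_\infty$.
\end{proof}

In this normalization we have not determined the precise dependence on $n$.

\section{The Problem of Ideals}\label{three}

Let $\varphi:[0,1]\to[0,\infty)$ be nondecreasing, with $\varphi(0)=0$. We say that $\varphi$ has the \emph{ideal property for $n$ generators} if the following holds. Whenever $f\in(\H)^n$ and $h\in\H$ satisfy $\|f\|\le1$ and $|h|\le\varphi(|f|)$ in $\D$, there is $g\in(\H)^n$ with $f\cdot g=h$.

The problem of ideals asks for a description of these functions. Wolff showed that $s^3$ has the property; see \cite[Ch.~VIII]{ga}. Treil \cite{tr2} showed that $s^2$ does not, and deduced this from his lower bound for the corona constant. In the positive direction, he improved results of Lin, Cegrell and Pau as follows \cite[Theorem 0.1]{tr3}.

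\begin{theorem}[Treil]\label{treil}
If $\psi:[0,\infty)\to[0,\infty)$ is bounded, nonincreasing and integrable, then $s^2\psi(\log s^{-2})$ has the ideal property for any number of generators.
\end{theorem}

We show that every function with the ideal property is majorized by one of these. No regularity of $\varphi$ is assumed.

\begin{theorem}\label{ideals}
Let $\varphi:[0,1]\to[0,\infty)$ be nondecreasing, with $\varphi(0)=0$. The following assertions are equivalent:
\begin{enumerate}
\item $\varphi$ has the ideal property for every number of generators;
\item $\varphi$ has the ideal property for two generators;
\item $\displaystyle\int_0^1\Bigl(\sup_{0<r\le s}\frac{\varphi(r)}{r^2}\Bigr)\frac{ds}s<\infty$.
\end{enumerate}
\end{theorem}

\begin{proof}
If (3) holds, then $\psi(y)=\sup\{\varphi(r)/r^2:0<r\le e^{-y/2}\}$ is nonincreasing and integrable. It is bounded, because $\varphi$ is. So Theorem \ref{treil} gives (1). Clearly (1) implies (2).

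Assume (2). If $\varphi$ vanishes near $0$, then (3) is obvious, so let $\varphi>0$ on $(0,1]$. Since $\varphi(s/2)\le\varphi(s-)\le\varphi(s)$, we may also assume that $\varphi$ is left continuous.

\medskip
{\sl Step 1:} The hypothesis of Proposition \ref{envelope} holds for some $C$.

Suppose not. Then for each $k\ge1$ there is a closed disk $\Gamma_k=(f_k,h_k)$ in $D_\varphi$ whose equation $f_k\cdot g=h_k$ has no solution of norm at most $k$. By Montel's theorem there is $\e_k>0$ such that the same is true of every holomorphic map $\D\to\C^3$ that is uniformly within $\e_k$ of $\Gamma_k$.

We join these disks by a standard approximation argument. Put
$$
\Delta_k=4k+\ov\D,\qquad E=[2,\infty)\cup\bigcup_{k\ge1}\Delta_k,\qquad B_j=\{|z|\le4j+2\},
$$
and $E_j=E\cap B_j$. We construct polynomial maps $P_j:\C\to\C^3$ with $P_j(E_j)\subset D_\varphi$, starting from a constant $P_0\in D_\varphi$.

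Given $P_j$, define a continuous map on $B_j\cup E_{j+1}$ as follows. On $B_j$ it equals $P_j$, and on $\Delta_{j+1}$ it equals $\Gamma_{j+1}(z-4j-4)$. On the two remaining segments it follows paths in the connected set $D_\varphi$. The compact set $B_j\cup E_{j+1}$ has connected complement. By Mergelyan's theorem, a polynomial map $P_{j+1}$ approximates our map as closely as we wish.

If the errors decrease fast enough, the $P_j$ converge locally uniformly to an entire map $P=(f,h)$ such that
$$
P(E)\subset D_\varphi,\qquad|P(z+4k)-\Gamma_k(z)|<\e_k\quad(z\in\ov\D,\ k\ge1).
$$
The set $E$ has the form $\{x+iy:x\ge2,\ |y|\le a(x)\}$ with $a$ continuous. For a small enough continuous function $a_1>0$, the simply connected domain
$$
\Omega=\{x+iy:x>2,\ |y|<a(x)+a_1(x)\}
$$
satisfies $P(\Omega)\subset D_\varphi$, and it contains every $\Delta_k$. By (2) and the Riemann mapping theorem, $f\cdot g=h$ has a bounded holomorphic solution $g$ in $\Omega$. Its restriction to $\Delta_k$, for $k>\sup_\Omega|g|$, contradicts the choice of $\e_k$.

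\medskip
{\sl Step 2:} We deduce (3). Let $Q$ be given by Proposition \ref{envelope}, and put
$$
q(t,\eta)=e^{-t}Q(t,\eta),\qquad\Psi(t)=e^{-t}\varphi(e^{t/2})\qquad(t<0).
$$
Take any points $t_1<\dots<t_l<t_{l+1}=-1$, and let $\eta_j=\frac12\varphi(e^{t_j/2})$. Lemma \ref{length}(2), applied to $Q(\cdot,\eta_j)/\eta_j$, gives
$$
q(t_{j+1},\eta_j)-q(t_j,\eta_j)\ge\tfrac14\Psi(t_j)(t_{j+1}-t_j-1).
$$
Since $\eta_j\le\eta_{j+1}$, we also have $q(t_{j+1},\eta_j)\le q(t_{j+1},\eta_{j+1})$. We add these inequalities and use $q\ge0$ and $q(-1,\eta_l)\le C\sqrt e$. This yields
\begin{equation}\label{sum}
\sum_{j=1}^l\Psi(t_j)(t_{j+1}-t_j-1)\le4C\sqrt e .
\end{equation}

For $k\ge2$ let $I_k=[-2^{k+1},-2^k]$ and $M_k=\sup_{I_k}\Psi$. Choose a point of $I_k$ at which $\Psi\ge M_k/2$. Apply \eqref{sum} to finitely many of these points, with all indices $k$ of the same parity. The gap that follows the point of $I_k$ has length at least $2^{k-1}$, so its term in \eqref{sum} is at least $2^{k-3}M_k$. Using both parities, we get $\sum_k2^kM_k<\infty$. Therefore
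$$
\int_{-\infty}^{-4}\sup_{y\le t}\Psi(y)\,dt\le\sum_{k\ge2}2^k\sum_{j\ge k}M_j\le2\sum_{j\ge2}2^jM_j<\infty .
$$
The integrand is then also bounded on $[-4,0)$. The substitution $s=e^{t/2}$ gives (3).
\end{proof}

\noindent{\bf Remark.} By Theorem \ref{ideals}, the function $s^2\bigl(\log(e/s)\bigr)^{-\alpha}$, $\alpha\ge0$, has the ideal property if and only if $\alpha>1$.

\end{document}
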